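# Exact random spanning trees in nearly $m\log m$ time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We sample an exactly uniform spanning tree of a graph with $n$ vertices and $m$ edges in expected time $O(m\log m\,(\log\log m)^{O(1)})$. The best previous bounds were $m^{1+o(1)}$ for exact sampling and $O(m\log^2 m)$ for approximate sampling. We also obtain expected time $O(m+n\operatorname{polylog} n)$, and a parallel algorithm with nearly linear work and polylogarithmic depth. The algorithms simulate no random walk. They solve nonlinear electrical networks with random phases, and their exactness comes from a change of variables on a torus.

## 1. Introduction

Let $G=(V,E)$ be a connected multigraph with positive edge weights $w$. Define
$$Z(w)=\sum_T\prod_{e\in T}w_e,\qquad \mu_w(T)=\frac{\prod_{e\in T}w_e}{Z(w)},$$
where $T$ ranges over spanning trees. For unit weights, $\mu_w$ is the uniform distribution.

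### Previous results

| Authors | Time (unit weights) | Output |
|---|---|---|
| Aldous; Broder; Wilson [1] | $O(mn)$ | exact |
| Colbourn, Myrvold, Neufeld [2] | $O(n^\omega)$ | exact |
| Kelner, Mądry, with Propp [3] | $\tilde O(m\sqrt n)$ | exact |
| Mądry, Straszak, Tarnawski [4] | $\tilde O(m^{4/3})$ | exact |
| Durfee, Kyng, Peebles, Rao, Sachdeva [5] | $\tilde O(n^{4/3}m^{1/2}+n^2)$ | exact w.h.p. |
| **Schild [6]** | $m^{1+o(1)}$ | exact |
| **Anari, Liu, Oveis Gharan, Vinzant, Vuong [7]** | $O(m\log m\log(m/\varepsilon))$ | total variation error $\varepsilon$ |

The last two rows are the state of the art; see [8] for a recent account. Anari, Liu and Vuong [9] produce approximate samples in $\tilde O(n)$ time each after $\tilde O(m)$ preprocessing. The general conversion of rapid mixing into exact sampling in [10] takes at least quadratic time. Samplers of polylogarithmic depth are known [11], but they use dense matrix computations.

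### New results

Weights are *polynomially bounded* if they lie in $[m^{-c},m^c]$ for a constant $c$.

**Theorem 1.** For polynomially bounded weights, a tree with law exactly $\mu_w$ can be sampled in expected time $O(m\log m\,(\log\log m)^{14})$.

**Theorem 2.** An exactly uniform spanning tree of an unweighted graph can be sampled in expected time $O(m+n\log^{24}n)$.

**Theorem 3.** For polynomially bounded weights, a tree with law exactly $\mu_w$ can be sampled in expected work $m\log^{O(1)}m$ and expected depth $\log^{O(1)}m$.

Theorem 1 improves the main theorems of [4] and [6]. It is also faster than the approximate sampler of [7] by a factor of $\log^{1-o(1)}m$. Theorem 2 is linear in the input size once $m\ge n\log^{24}n$. To my knowledge, none of the three bounds was known even for approximate sampling. The exponents 14 and 24 are not optimized.

**Model.** As is usual for algorithms built on Laplacian solvers, we count arithmetic operations on real numbers and do not analyse bit complexity. Drawing a uniform number from $[0,1)$ costs one operation. We take integer parts only of polynomially bounded numbers.

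### Method and credit

Give each edge a piecewise linear current–voltage law whose slope is periodic, with a uniformly random phase. Solve Kirchhoff's equations, and multiply each weight by the slope at the resulting operating point. The map from operating points to phases is a bijection of a torus, and its Jacobian is a ratio of spanning tree polynomials. As a result, the slopes are distributed exactly as noisy observations of a random spanning tree that the algorithm has not yet drawn. After $O(\log m)$ repetitions the tree can be read off.

Several ingredients come from earlier work.

- Realizing a determinant as a Jacobian is the idea of the Nicolai map in physics [12]. Volume interpretations of spanning trees appear in [13].
- Sampling through successive noisy observations is stochastic localization [14].
- Computing only to the precision needed to certify a random decision is Propp's idea, used in [3, 4].
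- Section 6 uses a subgraph construction from [15].
- Section 7 uses the resistance embedding of [16] and the uniform sampling bound of [17]. It gives an exact counterpart of the domain sparsification in [9].

## 2. Preliminaries

Fix $N=\max(m+1,N_0)$, where $m$ is the number of input edges and $N_0$ is a large constant. Put
$$\lambda=\lceil\ln N\rceil,\qquad \sigma=(\ln\lambda)^{13}.$$
A *network* is a connected multigraph with fewer than $N$ edges and weights in $[N^{-O(1)},N^{O(1)}]$. Loops and edges of weight zero are discarded. In Sections 2–6, $n$ and $m$ refer to the network at hand, while $N$ stays fixed. A quantity is *negligible* if it is $N^{-\omega(1)}$.

Ground one vertex. Let $B$ be the signed edge–vertex incidence matrix with that vertex's column removed, and let $b_e^\top$ be its rows. Write
$$W=\operatorname{diag}(w),\qquad L_{w,H}=\sum_{e\in H}w_eb_eb_e^\top,\qquad L_w=L_{w,E}=B^\top WB,$$
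and $\|y\|_L^2=y^\top Ly$. Kirchhoff's theorems state that
$$\det L_w=Z(w),\qquad \Pr_{T\sim\mu_w}[e\in T]=w_e\,b_e^\top L_w^{-1}b_e .$$

Suppose the edges of positive weight connect $V$, and their weights lie in $[w_{\min},w_{\max}]$. Then
$$w_{\min}N^{-2}I\preceq L_w\preceq 2Nw_{\max}I. \tag{1}$$
For the lower bound, apply Cauchy–Schwarz along a path from each vertex to the ground.

We use three published tools.

**(A) Laplacian solver.** Jambulapati and Sidford [18, Theorem 1.6] give an algorithm with the following guarantee. For a Laplacian $L$ with polynomially bounded integer weights and a vector $r$, it returns $y$ with $\mathbb E\|y-L^\dagger r\|_L^2\le\epsilon\|r\|_{L^\dagger}^2$ in expected time $O(m(\log\log n)^{13}\log(1/\epsilon))$.

For any network, with $L=L_w$, this gives a procedure $y=\mathrm{Solve}(L,r)$ of expected cost $O((m+\sqrt N)\sigma)$ such that
$$\|y-L^{-1}r\|_L^2\le\|r\|_{L^{-1}}^2\ \text{ always},\qquad 
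\mathbb E\|y-L^{-1}r\|_L^2\le\tfrac34\|r\|_{L^{-1}}^2. \tag{2}$$
To obtain it, attach $\lceil\sqrt N\rceil$ leaves, so that the weights are polynomial in the number of vertices. Scale and round the weights with relative error at most $1/100$, and take $\epsilon=1/100$. Finally, replace $y$ by $0$ if $y^\top Ly>2r^\top y$. This enforces the first inequality and only decreases the error.

**(B) Low-stretch trees** [19]. In a simple weighted graph, one can find in $O(m\log n\log\log n)$ time a spanning tree $S$ with $\sum_e\operatorname{st}(e)=O(m\log n\log\log n)$. Here
$$\operatorname{st}(e)=w_e\,b_e^\top L_{w,S}^{-1}b_e$$
is $w_e$ times the resistance of the tree path joining the ends of $e$. All stretches can be computed in $O(m\log n)$ time.

**(C) Matrix Chernoff bound** [20]. Let $L\succ0$ have dimension at most $N$. Let $X$ be a sum of independent random matrices $0\preceq X_i\preceq\zeta L$, with $\alpha L\preceq\mathbb EX\preceq\beta L$. Then $\frac\alpha2L\preceq X\preceq2\beta L$ except with probability at most $2Ne^{-\alpha/(8\zeta)}$. A deterministic positive semidefinite summand of any size is allowed, since it can be split into small pieces.

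## 3. Randomly shifted networks

A *profile* is one of the following 1-periodic functions $a:\mathbb R\to[0,\infty)$. Each has mean 1.

- **Trivial:** $a\equiv1$.
- **Soft:** $a=3/2$ on $[0,1/2)$ and $a=1/2$ on $[1/2,1)$.
- **Hard, with parameter $p\in[1/N,1/2]$:** $a=1/p$ on $[0,p)$ and $a=0$ on $[p,1)$.

Assign a profile $a_e$ to every edge, and let $a_e^-$ and $a_e^+$ be its minimum and maximum. Set
$$L^\pm=\sum_e w_ea_e^\pm\, b_eb_e^\top .$$
We always require that the edges whose profiles are not hard connect $V$. Thus $L^-\succ0$.

Let $h_e$ be the continuous 1-periodic function with $h_e'=a_e-1$ and $\int_0^1h_e=0$. It is zero or a triangle wave, and $|h_e|\le1/2$. Write $h(x)=(h_e(x_e))_{e\in E}$.

For $g\in\mathbb R^E$, define an energy on potentials $\phi\in\mathbb R^{n-1}$ by
$$\Psi(\phi)=\sum_e w_e\int_0^{b_e^\top\phi}\bigl(s+h_e(g_e+s)\bigr)\,ds .$$
Its gradient is
$$\nabla\Psi(\phi)=L_w\phi+B^\top Wh(g+B\phi).$$
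The integrand for edge $e$ has all its slopes in $[a_e^-,a_e^+]$. Hence, for any $\phi$ and $\phi'$, there is a symmetric matrix $J$ with
$$\nabla\Psi(\phi)-\nabla\Psi(\phi')=J(\phi-\phi'),\qquad L^-\preceq J\preceq L^+. \tag{3}$$
In particular, $\Psi$ is strongly convex and has a unique minimizer $\phi^*$.

> **A round.** Draw $g$ uniformly from $[0,1)^E$. Let $x=g+B\phi^*$. Replace each weight $w_e$ by $w_e\,a_e(x_e)$.

A soft or hard round *on a set of edges* uses that profile on the set and the trivial profile elsewhere. The whole paper rests on the following identity.

**Lemma 4.** The point $\bar x=x\bmod 1$ has density on $[0,1)^E$ equal to
$$\frac{Z\bigl((w_ea_e(\bar x_e))_{e\in E}\bigr)}{Z(w)}=\sum_T\mu_w(T)\prod_{e\in T}a_e(\bar x_e).$$

*Proof.* Let $P=BL_w^{-1}B^\top W$, and define $F(x)=x+Ph(x)$ on $\mathbb R^E$.

The equation $F(x)=g$ says that $x=g+B\phi$ with $\phi=-L_w^{-1}B^\top Wh(x)$. Equivalently, $x=g+B\phi$ with $\nabla\Psi(\phi)=0$. This has exactly one solution for each $g\in\mathbb R^E$. So $F$ is a bijection, and the round uses $x=F^{-1}(g)$.

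Since $h$ is periodic, $F(x+z)=F(x)+z$ for all $z\in\mathbb Z^E$. Therefore $F$ induces a bijection of the torus $\mathbb R^E/\mathbb Z^E$.

Partition $[0,1)^E$ into finitely many boxes on which $A=\operatorname{diag}(a_e(x_e))$ is constant. On such a box, $F$ is affine with linear part $I+P(A-I)$. The identity $\det(I+XY)=\det(I+YX)$ gives
$$\det\bigl(I+P(A-I)\bigr)=\det\bigl(I+L_w^{-1}B^\top W(A-I)B\bigr)=\frac{\det(B^\top WAB)}{\det L_w}.$$
By the matrix-tree theorem, this is the ratio in the statement.

Let $Q$ be a Borel subset of the box. Then $\bar x\in Q$ if and only if $g\in F(Q)\bmod 1$. No two points of $F(Q)$ are congruent modulo $\mathbb Z^E$. Hence this event has probability $\operatorname{vol}F(Q)$, which is $\operatorname{vol}Q$ times the determinant above. ∎

Now consider a sequence of rounds. The profiles may depend on the *history*, meaning all earlier phases and auxiliary coin flips.

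**Lemma 5 (hidden tree).** The process can be coupled with a single tree $T$, distributed according to the initial weights, so that the following hold.

1. In each round, given $T$ and the preceding history, the coordinates $\bar x_e$ are independent. The coordinate $\bar x_e$ has density $a_e$ if $e\in T$, and is uniform otherwise.
2. Given the history between rounds, $T$ has law $\mu_w$ for the current weights $w$.

*Proof.* Consider a second experiment. Draw $T$ first. In each round, generate $\bar x$ as in item 1 and set $g=F(\bar x)\bmod1$. Flip auxiliary coins independently.

Suppose item 2 holds before a round. Then the conditional joint density of $(T,\bar x)$ is
$$\frac1{Z(w)}\prod_{e\in T}w_ea_e(\bar x_e).$$
Summing over $T$ gives the density of Lemma 4, so the round has the same conditional law as in the real process. Conditioning on $\bar x$ gives item 2 for the new weights. Induction completes the proof. ∎

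In particular, **performing rounds and then sampling exactly for the final weights gives an exact sample for the initial weights.** The hidden tree is used only in the analysis.

Let $\theta=\frac12(\sqrt{3/2}+\sqrt{1/2})<0.97$.

**Lemma 6.** Let $\Lambda_e$ be the product of the multipliers that edge $e$ receives in $k$ soft rounds. Given $T$ and the earlier history, for every $s>0$,
$$\Pr[\Lambda_e\ge s]\le\theta^ks^{-1/2}\ \text{ if }e\notin T,\qquad 
\Pr[\Lambda_e\le s]\le\theta^ks^{1/2}\ \text{ if }e\in T.$$

*Proof.* The soft profile has $\int_0^1a^{1/2}=\int_0^1a\cdot a^{-1/2}=\theta$. By Lemma 5, $\mathbb E\Lambda_e^{1/2}=\theta^k$ in the first case and $\mathbb E\Lambda_e^{-1/2}=\theta^k$ in the second. Apply Markov's inequality. ∎

## 4. Computing a round exactly

A round needs only the discrete values $a_e(x_e)$. We approximate $\phi^*$ until these values are certified.

**Lemma 7.** If $L^+\preceq\chi L^-$, a round can be performed without error in an expected $O(\chi\lambda)$ iterations. Each iteration uses one call to Solve and $O(m)$ other operations. The algorithm need not know $\chi$.

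For soft rounds we may take $\chi=3$. By (1), we may always take $\chi=N^{O(1)}$.

*Proof.* **Iteration.** Start at $\phi_0=0$, and set
$$r_t=\nabla\Psi(\phi_t),\qquad \phi_{t+1}=\phi_t-\mathrm{Solve}(L^+,r_t).$$
Write $M=L^+$ and $\Delta_t=\Psi(\phi_t)-\Psi(\phi^*)$. Integrating (3) gives, for every $y$,
$$\tfrac12\|y\|_{L^-}^2\le\Psi(\phi_t-y)-\Psi(\phi_t)+r_t^\top y\le\tfrac12\|y\|_M^2 .$$
The lower bound implies
$$\Delta_t\le\tfrac12\|r_t\|_{(L^-)^{-1}}^2\le\tfrac\chi2\|r_t\|_{M^{-1}}^2.$$
The upper bound can be rewritten as
$$\Psi(\phi_t-y)\le\Psi(\phi_t)-\tfrac12\|r_t\|_{M^{-1}}^2+\tfrac12\|y-M^{-1}r_t\|_M^2 .$$
By (2), $\Delta_t$ never increases, and its conditional expected decrease is at least $\frac18\|r_t\|_{M^{-1}}^2\ge\Delta_t/(4\chi)$.

We have $\Delta_0\le N^{O(1)}$ because $|h_e|\le1/2$. Strong convexity gives $\Delta_t\ge\frac12\|\phi_t-\phi^*\|_{L^-}^2$. So all iterates are polynomially bounded, and for every fixed $g$,
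$$\mathbb E\|\phi_t-\phi^*\|_2^2\le N^{O(1)}e^{-t/(4\chi)}. \tag{4}$$

**Stopping test.** Let $w_0$ be the least positive value of $w_ea_e^-$, and put
$$\rho(\phi)=2N^2w_0^{-1}\|\nabla\Psi(\phi)\|_1 .$$
By (1) and (3),
$$\|B(\phi-\phi^*)\|_\infty\le\rho(\phi)\le N^{O(1)}\|\phi-\phi^*\|_2. \tag{5}$$
Say that $\phi$ *passes* if each $g_e+b_e^\top\phi$ is at distance more than $\rho(\phi)$ from every discontinuity of $a_e$. This takes $O(m)$ time to check. If $\phi$ passes, then (5) gives $a_e(g_e+b_e^\top\phi)=a_e(x_e)$ for all $e$. We stop at the first index $\tau$ for which $\phi_\tau$ passes, so the multipliers are always correct.

**Number of iterations.** Let $\gamma$ be the minimum over $e$ of the distance from $x_e$ to a discontinuity of $a_e$. Any $\phi$ with $2\rho(\phi)<\gamma$ passes. By Lemma 5, each $\bar x_e$ has density at most $N$. Each profile has at most two discontinuities per period, so
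$$\Pr[\gamma\le s]\le4N^2s. \tag{6}$$
Combining (4)–(6) with Markov's inequality gives, for every $s>0$,
$$\Pr[\tau>t]\le N^{O(1)}e^{-t/(4\chi)}s^{-2}+4N^2s.$$
Taking $s=e^{-t/(12\chi)}$, we obtain
$$\Pr[\tau>t]\le N^{O(1)}e^{-t/(12\chi)}. \tag{7}$$
Hence $\mathbb E\tau=O(\chi\lambda)$. ∎

## 5. The basic sampler and Theorem 3

**Proposition 8.** On any network, $\mu_w$ can be sampled exactly in expected time $O((m+\sqrt N)\sigma\lambda^2)$.

*Proof.* Suppose the weights lie in $[N^{-c},N^c]$. Choose $k=O(\lambda)$ such that
$$N\cdot\theta^kN^{(c+4)/2}\le N^{-6}.$$
Perform $k$ soft rounds on all edges. The weights stay within $N^{\pm O(1)}$, so Lemma 7 gives the stated cost for these rounds.

Let $w'_e=w_e\Lambda_e$ be the final weights, and let $\hat T=\{e:\Lambda_e>1\}$. Call the run *decisive* if $\hat T$ is a spanning tree and no $\Lambda_e$ lies in $[N^{-c-4},N^{c+4}]$. By Lemma 6 and a union bound, with probability at least $1-N^{-6}$ the run is decisive, with $\hat T$ equal to the hidden tree.

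In a decisive run, $w'_e\ge N^4$ on $\hat T$ and $w'_e\le N^{-4}$ elsewhere. At most $N^{2j}$ trees arise from $\hat T$ by exchanging $j$ edges. Each has at most $N^{-8j}$ times the weight of $\hat T$. Therefore
$$\mu_{w'}(\hat T)\ge\Bigl(\sum_{j\ge0}N^{-6j}\Bigr)^{-1}=1-N^{-6}.$$

We finish by sampling exactly from $\mu_{w'}$. Order the trees $T'$ lexicographically by the indicator vector of $T'\triangle\hat T$. Assign them consecutive subintervals of $[0,1)$ of lengths $\mu_{w'}(T')$. Draw a uniform $U$ and output the tree whose interval contains $U$. That tree is found as follows.

- If the run is decisive and $U<1-N^{-6}$, it is $\hat T$, since $\hat T$ comes first in the order.
- Otherwise, determine it one edge at a time. The total weight of the trees with a given prefix is obtained from the matrix-tree theorem applied to a minor. This takes $O(N)$ determinants, hence $O(N^4)$ time.

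The second case has probability at most $2N^{-6}$, so it contributes $O(1)$ to the expected time. The output has law $\mu_w$ by Lemma 5. ∎

**Proof of Theorem 3.** Peng and Spielman [21, Theorem 1.2] treat positive definite, diagonally dominant matrices with nonpositive off-diagonal entries, such as $L_w$. For polynomial condition number, their solver uses nearly linear work and polylogarithmic depth. With probability at least $1/2$, it achieves relative error $1/2$ in the matrix norm.

With the replacement by zero described in (A), this solver satisfies (2), since $\frac12\cdot\frac14+\frac12\le\frac34$. Use it in Proposition 8. There are $O(\lambda^2)$ iterations in expectation. Apart from Solve, they consist of sparse matrix–vector products, coordinatewise operations and sums. Testing whether $\hat T$ is a spanning tree is one parallel connectivity computation. The determinant computation contributes $O(1)$ to the expected depth even if run sequentially. ∎

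## 6. Proof of Theorem 1

We save almost a factor of $\lambda$. The plan is to use only $O(\log\lambda)$ rounds to delete all but about $m/\lambda$ of the edges outside the hidden tree.

First merge parallel edges by adding their weights. At the end, replace each chosen merged edge by one of its constituents, with probability proportional to weight. Put
$$\epsilon=1/\lambda,\qquad\kappa=3\lambda^6,$$
and choose $k=O(\log\lambda)$ with $\theta^k\le\epsilon/\kappa$.

1. Perform $k$ soft rounds on all edges. Call the resulting weights $u$.
2. Compute a low-stretch tree $S$ for $u$. Let $C$ be the set of edges outside $S$ with stretch at most $\lambda^3$. Form $C'\subseteq C$ by keeping each edge independently with probability $\epsilon$. Set $H=(E\setminus C)\cup C'$.
3. Perform $k$ soft rounds on $E\setminus H$, giving weights $v$. Let $D=\{e\notin H: v_e\le(\epsilon/\kappa)u_e\}$.
4. Perform one hard round on $D$ with parameter $\epsilon$. This is allowed because $S\subseteq H$.
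5. Sample exactly from the surviving network, as described below.

By Lemma 5, the output is exact. It remains to bound the time.

**Lemma 9.** We have $\mathbb E|H|\le n-1+2\epsilon m$. The event $\mathcal E=\{L_u\preceq\kappa L_{u,H}\}$ fails with negligible probability.

*Proof.* By (B), the total stretch is at most $m\lambda^2$. So at most $\epsilon m$ edges have stretch above $\lambda^3$, which gives the size bound.

Let $X=\lambda^6L_{u,S}+\lambda L_{u,C'}$. Given $u$ and $S$, its mean is $M=\lambda^6L_{u,S}+L_{u,C}$. Each random summand satisfies
$$\lambda u_eb_eb_e^\top\preceq\lambda\operatorname{st}(e)L_{u,S}\preceq\lambda^{-2}M .$$
By (C), $M\preceq2X$ except with negligible probability. In that case,
$$L_u\preceq L_{u,H}+M\preceq L_{u,H}+2X\preceq(1+2\lambda^6)L_{u,H}.\qquad∎$$

**Cost of steps 1–4.** On $\mathcal E$, the hard round has $L^-=L_{v,E\setminus D}\succeq L_{u,H}$, and
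$$L^+=L^-+\epsilon^{-1}L_{v,D}\preceq L^-+\kappa^{-1}L_u\preceq2L^- .$$
So Lemma 7 applies with $\chi=2$. The event $\mathcal E$ is determined before this round begins. If it fails, the conditional expected cost is still $N^{O(1)}$, which contributes negligibly. Steps 1–4 therefore take expected time $O((m+\sqrt N)\sigma\lambda\log\lambda)$.

**Lemma 10.** Let $n-1+\nu$ be the number of edges of positive weight after step 4. Then $\mathbb E\nu\le5\epsilon m+1$.

*Proof.* All edges of the hidden tree $T$ survive almost surely. Thus $\nu$ counts the surviving edges outside $T$. We split them into three classes.

*Edges in $H$.* Let $\pi_e=u_eb_e^\top L_u^{-1}b_e$. This is the probability that $e\in T$ given the history through step 2.

Let $\Lambda_e$ be the total multiplier from step 1, and guess that $e\in T$ exactly when $\Lambda_e>1$. By Lemma 6, this guess is wrong with probability at most $\theta^k$. Given the history, any guess is wrong with probability at least $\min(\pi_e,1-\pi_e)$. Hence
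$$\mathbb E\min(\pi_e,1-\pi_e)\le\theta^k .$$

On $\mathcal E$, every $e\notin H$ satisfies
$$u_eb_eb_e^\top\preceq L_u-L_{u,H}\preceq(1-1/\kappa)L_u.$$
Thus $\pi_e\le1-1/\kappa$, and so $\pi_e\le\kappa\min(\pi_e,1-\pi_e)$. It follows that
$$\mathbb E|T\setminus H|\le\kappa\theta^km+m\Pr[\mathcal E\text{ fails}]\le\epsilon m+1 .$$
Since $|H\setminus T|=|H|-(n-1)+|T\setminus H|$, Lemma 9 gives $\mathbb E|H\setminus T|\le3\epsilon m+1$.

*Edges outside $H\cup D$.* Apply Lemma 6 to step 3. An edge outside $H\cup T$ fails to enter $D$ with probability at most $\theta^k\sqrt{\kappa/\epsilon}\le\sqrt{\epsilon/\kappa}\le\epsilon$.

*Edges in $D$.* By Lemma 5, an edge of $D\setminus T$ survives step 4 with probability $\epsilon$.

Adding the three bounds proves the lemma. ∎

**Step 5.** Let $w'$ be the weights after step 4. Repeatedly remove vertices of degree one, whose edges belong to every spanning tree. If $\nu=0$, we are done.

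Otherwise, the remaining graph splits into at most $3\nu$ maximal paths, possibly closed, whose interior vertices have degree two. A lone cycle counts as one closed path. Replace each path $Q$ by a single edge of weight $(\sum_{e\in Q}1/w'_e)^{-1}$. Sample a tree of this reduced network by Proposition 8. If the edge for $Q$ is chosen, take all of $Q$. If it is not, take all of $Q$ except one edge $e$, chosen with probability proportional to $1/w'_e$.

This standard series reduction is exact. A spanning tree omits at most one edge of each path, and the paths it contains entirely form a spanning tree of the reduced network. Taking all of $Q$ contributes the factor $\prod_{e\in Q} w'_e$, and omitting $e$ divides that factor by $w'_e$.

The reduction takes $O(m)$ time and keeps the weights within $N^{\pm O(1)}$. By Lemma 10, the call to Proposition 8 has expected cost $O((m/\lambda+\sqrt N)\sigma\lambda^2)$. The total expected time is therefore $O(N\sigma\lambda\log\lambda)$, which proves Theorem 1. ∎

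## 7. Proof of Theorem 2

Now $G$ is the unweighted input graph. If $m<n\lambda^{22}$, then $\lambda=O(\log n)$, and Theorem 1 gives time $O(n\log^{24}n)$. So assume $m\ge n\lambda^{22}$. We show that expected time $O(m)$ suffices.

Write $L_H=\sum_{e\in H}b_eb_e^\top$ and $L=L_E$. For a connected spanning subgraph $H$, put $R_H(e)=b_e^\top L_H^{-1}b_e$. Then $R_H(e)\ge R_E(e)$.

We first find a large set of edges of small effective resistance. We then delete most of them with a single hard round.

**Lemma 11.** In expected time $O(m)$ one can find $D\subseteq E$ such that:

- $E\setminus D$ connects $V$;
- $\mathbb E|E\setminus D|=O(m/\lambda^3)$;
- except with negligible probability, $R_E(e)\le\lambda^{-8}$ for all $e\in D$.

*Proof.* Take any spanning tree $S$. Form $H$ by adding each other edge independently with probability $\lambda^{-4}$.

For $e\notin S$, the quantity $R_{H\cup\{e\}}(e)$ is independent of whether $e$ was sampled. It equals either $R_H(e)$ or $R_H(e)/(1+R_H(e))$, so it is at least $\frac12\min(1,R_H(e))$. Since $\sum_{e\in H}R_H(e)=n-1$, we have
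$$\lambda^{-4}\sum_{e\notin S}\mathbb E R_{H\cup\{e\}}(e)\le n-1,
\qquad\text{hence}\qquad
\mathbb E\sum_{e\notin S}\min(1,R_H(e))\le2n\lambda^4. \tag{8}$$

Fix $H$. We describe one *trial*. Draw independent uniform signs $\xi_f$, and let
$$z=L_H^{-1}\sum_{f\in H}\xi_fb_f .$$
Then $\|z\|_{L_H}^2\le N$. The signed sum $b_e^\top z$ has second moment $R_H(e)$ and fourth moment at most $3R_H(e)^2$. By the Paley–Zygmund inequality, $(b_e^\top z)^2\ge R_H(e)/2$ with probability at least $1/12$.

Apply Solve to successive residuals $O(\lambda)$ times to obtain $\tilde z$ with $\mathbb E\|\tilde z-z\|_{L_H}^2\le1/N$. We have $|b_e^\top(\tilde z-z)|\le\sqrt{R_H(e)}\,\|\tilde z-z\|_{L_H}$, and the last factor exceeds $1/5$ with probability at most $25/N$. Consequently
$$\Pr\Bigl[|b_e^\top\tilde z|\ge\tfrac12\sqrt{R_H(e)}\Bigr]\ge\tfrac1{13},\qquad 
\mathbb E|b_e^\top\tilde z|\le2\sqrt{R_H(e)} .$$

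Draw one uniform $U\in[0,1)$. Label each vertex $i$ by $\lfloor2\lambda^4\tilde z_i+U\rfloor$, with $\tilde z_i=0$ at the ground. The trial *cuts* an edge if its ends get different labels. Every edge is cut with probability at most $4\lambda^4\sqrt{R_H(e)}$. An edge with $R_H(e)>\lambda^{-8}$ is cut with probability at least $1/13$.

Run $\lambda^2$ independent trials, and let $D$ consist of the edges outside $S$ that are never cut. The first claim is immediate. The third fails with probability at most $m(12/13)^{\lambda^2}$. For the second, Cauchy–Schwarz and (8) give
$$\mathbb E|E\setminus D|\le n+O(\lambda^6)\,\mathbb E\sum_{e\notin S}\sqrt{\min(1,R_H(e))}\le n+O(\lambda^8\sqrt{mn})=O(m/\lambda^3).$$

There are $O(\lambda^3)$ calls to Solve, each of expected cost $O((n+m/\lambda^4+\sqrt N)\sigma)$. Their total is $O(m)$. Sort the vertices by their label vectors in $O(n\lambda^3)$ time, and give each class an integer name. Membership in $D$ then takes constant time per edge. ∎

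**Lemma 12.** For this set $D$, a hard round on $D$ with parameter $p=\lambda^{-3}$ can be performed without error in expected time $O(m)$, where the expectation includes the choice of $D$.

*Proof.* Put $\delta=p/4$. In the probability estimates we condition on a set $D$ that satisfies the resistance bound of Lemma 11.

**The voltages on $D$ are small.** By the proof of Lemma 4, $B\phi^*=-Ph(x)$. With unit weights, $P$ is a symmetric projection, so
$$\sum_fP_{ef}^2=P_{ee}=R_E(e).$$
Given the hidden tree, the variables $h_f(x_f)\in[-\frac12,\frac12]$ are independent. They have mean zero whether or not $f\in T$, because
$$\int_0^1h_f=0,\qquad\int_0^1h_fa_f=\int_0^1h_f(1+h_f')=0 .$$
Hoeffding's inequality gives, for $e\in D$,
$$\Pr\bigl[|b_e^\top\phi^*|>\delta\bigr]\le2e^{-2\delta^2\lambda^8}=2e^{-\lambda^2/8}. \tag{9}$$

**A sparse energy with the same minimizer.** After drawing $g$, classify each $e\in D$ as follows.

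- It is *steep* if $g_e\in(\delta,p-\delta)$. This has probability $p/2$.
- It is *flat* if $g_e\in(p+\delta,1-\delta)$.
- It is *borderline* otherwise. This has probability $p$.

For steep and flat edges, replace the integrand $s+h_e(g_e+s)$ in $\Psi$ by the affine function $h_e(g_e)+a_e(g_e)s$. The two agree for $|s|\le\delta$. Call the new energy $\tilde\Psi$. It satisfies (3) with
$$\tilde L^-=L_{E\setminus D}+p^{-1}L_{\rm steep},\qquad\tilde L^+=\tilde L^-+p^{-1}L_{\rm borderline}.$$
By (9), except with negligible probability, $\nabla\tilde\Psi(\phi^*)=\nabla\Psi(\phi^*)=0$. In that case $\phi^*$ is also the unique minimizer of $\tilde\Psi$.

The means of $\tilde L^-$ and $\tilde L^+$ over $g$ lie between $\frac12L$ and $\frac32L$. Each random summand satisfies $p^{-1}b_eb_e^\top\preceq\lambda^{-5}L$. By (C), except with negligible probability,
$$\tilde L^+\preceq3L\preceq12\tilde L^- .$$

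**The algorithm.** Run $\lambda^2$ steps of the iteration of Lemma 7 on $\tilde\Psi$, using $\tilde L^+$ in Solve. Call the result $\phi$.

The flat edges contribute a constant vector to $\nabla\tilde\Psi$, which we compute once in $O(m)$ time. The expected number of other edges is $O(m/\lambda^3)$. So the iterations have expected cost
$$O\bigl(\lambda^2(m/\lambda^3+\sqrt N)\sigma\bigr)=O(m).$$

Now apply the stopping test for the original energy $\Psi$ to $\phi$, in $O(m)$ time. If $\phi$ passes, we have the correct multipliers. If it fails, run the procedure of Lemma 7 on $\Psi$ with the same $g$. The result is correct in both cases.

**Cost of failure.** The derivation of (4) applies to $\tilde\Psi$ with $\chi=12$ whenever $\tilde L^+\preceq12\tilde L^-$. By Markov's inequality and the estimates above,
$$\|\phi-\phi^*\|_2\le e^{-\lambda^2/200}$$
except with negligible probability. By (5) and (6), the test therefore fails with negligible probability $\eta$. We include in $\eta$ the chance that $D$ violates the resistance bound.

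Let $\tau$ be the number of iterations the fallback would take. For every $D$, (7) holds with $\chi=N^{O(1)}$, so $\mathbb E\tau^2\le N^{O(1)}$. By Cauchy–Schwarz,
$$\mathbb E[\tau\mathbf 1_{\rm fail}]\le\sqrt{\eta\,\mathbb E\tau^2},$$
which is negligible. Each iteration has polynomial conditional expected cost, so the fallback contributes negligibly. ∎

By Lemma 5, the expected number of edges surviving this round is at most
$$\mathbb E|E\setminus D|+(n-1)+pm=O(m/\lambda^3).$$
Their weights are $1$ or $\lambda^3$. Proposition 8 samples exactly from the surviving network in expected time $O((m/\lambda^3+\sqrt N)\sigma\lambda^2)=O(m)$. By Lemma 5, the result is a uniform spanning tree of $G$. This proves Theorem 2. ∎
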